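\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{remark}
\newtheorem{remarks}[equation]{Remarks}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\tZ}{\widetilde{Z}}

\begin{document}

\title{Collisions of orbits in families of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a one-parameter family of non-exceptional rational maps, and let $a,b$ be active, dynamically independent marked points. We study the parameters at which the orbits of $a$ and $b$ meet. Over complex function fields we show that these parameters have bounded height. Over $\Qbar$ we show this for the parameters at which the orbits meet non-transversally. For polynomial families over $\Qbar$ we deduce that the zeros of $f^n(a)-f^n(b)$ are simple outside a finite set independent of $n$.
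\end{abstract}

\maketitle

\section{Introduction}

The Manin--Mumford conjecture is about torsion points. The conjectures of Pink and Zilber go further, and allow points whose coordinates satisfy relations without being torsion. Following Masser and Zannier \cite{MZ} and Baker and DeMarco \cite{BD}, Ghioca, Hsia and Tucker \cite{GHT} proposed a Pink--Zilber problem for families of rational maps. Their theorem concerns parameters at which two marked points are both preperiodic, and so it belongs to the Manin--Mumford part of that problem. This part has since been studied in depth through the equidistribution of small points; see \cite{FG,JX,GS,DM}. We consider the other part, where the orbits of two marked points meet and neither point need be preperiodic or small.

Let $k$ be a number field or the function field of a complex curve. Let $B$ be a smooth geometrically irreducible curve over $k$, let $f\in k(B)(z)$ have degree $d\ge2$, and let $a,b\in\bP^1(k(B))$. We remove from $B$ the finitely many $t$ at which $f$ does not specialize to a map $f_t$ of degree $d$. Put
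\[
K=\kbar(B),\qquad F=(f,f),\qquad a_m=f^m(a),\qquad b_n=f^n(b).
\]
The point $a$ is \emph{active} if its canonical height over the function field $K/\kbar$ is positive. If $f$ is not isotrivial, this means that $a$ is not preperiodic \cite{Baker}. The points $a,b$ are \emph{independent} if $(a,b)$ lies on no $F$-preperiodic curve in $\bP^1\times\bP^1$ over $\Kbar$. A map is \emph{exceptional} if it is a Latt\`es map, or is conjugate to $z^{\pm d}$ or to plus or minus a Chebyshev polynomial. Throughout the paper we assume:
\begin{equation}\label{H}
\text{$f$ is not exceptional, and $a,b$ are active and independent.}
\end{equation}
In particular $a_m\ne b_n$ for all $m,n\ge0$. We call $(m,n)$ a \emph{collision at} $t\in B(\kbar)$ if $a_m(t)=b_n(t)$.

For curves in tori, the first step towards the Pink--Zilber conjecture was the bounded height theorem of Bombieri, Masser and Zannier \cite{BMZ1}. A dynamical analogue was proposed over number fields by DeMarco, Ghioca, Krieger, Nguyen, Tucker and Ye \cite{DGKNTY}. We use the following form, for a single family of maps.

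\begin{conjecture}\label{conj}
The parameters $t\in B(\kbar)$ at which there is a collision form a set of bounded height.
\end{conjecture}

Special polynomial cases are proved in \cite{DGKNTY}, for instance $f_t(z)=z^2+t$ with constants $a,b$ of which exactly one is an algebraic integer. The difficulty is visible from the canonical height $\hh_t$ of $f_t$. A collision gives only $d^m\hh_t(a(t))=d^n\hh_t(b(t))$, and for $m=n$ this neither bounds the two heights nor makes them small.

A collision $(m,n)$ at $t$ is a \emph{first} collision if $\min(m,n)=0$ or $a_{m-1}(t)\ne b_{n-1}(t)$. It is \emph{multiple} if, for some $i\ge0$, the graphs of $a_{m+i}$ and $b_{n+i}$ are tangent at $t$. Tangency is a second condition on the single parameter $t$, so a multiple collision is an unlikely intersection. Our first result shows that tangency does force the heights to be small.

\begin{thm}\label{main}
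Let $k$ be a number field.
\begin{enumerate}
\item[(i)] The parameters at which there is a multiple collision form a set of bounded height.
\item[(ii)] There is a constant $C$ with the following property. For each $\epsilon>0$ there is a finite subset of $B(\Qbar)$ outside which every multiple first collision $(m,n)$ at $t$ satisfies
\[
\hh_t(a(t))+\hh_t(b(t))\le\epsilon+C\,\frac{m+n+1}{d^{\min(m,n)}}.
\]
If $f$ is not isotrivial, one may take $\epsilon=0$.
\end{enumerate}
\end{thm}

Wherever the Bogomolov form of the question in \cite{GHT} is available, we obtain finiteness.

\begin{cor}\label{finite}
Let $k$ be a number field, and assume one of the following:
\begin{enumerate}
\item[(a)] $f$ is a family of polynomials;
\item[(b)] $f$ is isotrivial;
\item[(c)] $d=2$, and $a,b$ are the critical points of $f$.
\end{enumerate}
Then there are a finite set $\Sigma$ and a constant $C$ such that every multiple first collision $(m,n)$ at a parameter outside $\Sigma$ has $d^{\min(m,n)}\le C(m+n+1)$. In particular, for each integer $e$ there are only finitely many $t$ at which the graphs of $a_{n+e}$ and $b_n$ are tangent for some $n$.
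\end{cor}

Here is a special case, for families considered in \cite{BD,GHT}.

\begin{cor}\label{example}
Let $P\in\Qbar[z]$ have degree at least $2$, let $f_t=P+t$, and let $a,b\in\Qbar$ satisfy $P(a)\ne P(b)$. There is a finite set $\Sigma\subset\Qbar$ such that, for every $n\ge1$, all roots of the polynomial $f_t^n(a)-f_t^n(b)\in\Qbar[t]$ outside $\Sigma$ are simple.
\end{cor}

\begin{proof}
For each constant $c$ the polynomial $f_t^n(c)$ has degree $d^{n-1}$ in $t$. Thus $a$, $b$ and the finite critical points are active, and $f$ is not exceptional. The point $a$ is preperiodic at infinitely many parameters \cite{GHT}. If $a,b$ were not independent, $b$ would be preperiodic at all but finitely many of them, and the main theorem of \cite{GHT} would give $P(a)=P(b)$. So \eqref{H} holds and Corollary~\ref{finite} applies.
\end{proof}

Over function fields we prove Conjecture~\ref{conj} in full, and for all preperiodic curves at once. For a curve $V\subset\bP^1\times\bP^1$ over $\Kbar$, write $V_t$ for the fibre at $t$ of its Zariski closure in $B\times\bP^1\times\bP^1$.

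\begin{thm}\label{ff}
Let $k$ be the function field of a complex curve.
\begin{enumerate}
\item[(i)] The set of $t\in B(\kbar)$ such that $(a(t),b(t))\in V_t$ for some $F$-preperiodic curve $V$ has bounded height. In particular, Conjecture~\ref{conj} holds.
\item[(ii)] There is $c>0$ such that, for all but finitely many $t$, every first collision $(m,n)$ at $t$ satisfies
\[
[k(t):k]\ge c\bigl(d^m\hh_t(a(t))+d^n\hh_t(b(t))\bigr).
\]
\end{enumerate}
\end{thm}

\begin{remarks}
(a) There are $O(d^m+d^n)$ parameters with collision $(m,n)$. So by Theorem~\ref{ff}(ii), those at which it is a first collision and both canonical heights exceed a given $\epsilon>0$ fall into a number of Galois orbits that is bounded independently of $m$ and $n$.

(b) Finiteness theorems for tangencies were known in algebraic groups: see Corvaja, Demeio, Masser and Zannier \cite{CDMZ} and Ulmer and Urz\'ua \cite{UU} for elliptic surfaces, and March\'e and Maurin \cite{MM} for tori. In our setting there is no group law.

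(c) These results fall short of a dynamical Pink--Zilber theorem. Over number fields we do not control transversal collisions, so we do not prove Conjecture~\ref{conj} there. See Section~\ref{further}.
\end{remarks}

The proofs go back a fixed number $J$ of steps from a first collision. The point $(a_{m-J}(t),b_{n-J}(t))$ then lies on one of finitely many curves of large genus. For Theorem~\ref{main}, the tangency supplies a tangent vector to the total space of that curve. The height of this vector grows only linearly in $m+n$, while the height of the point grows exponentially. Ampleness of a cotangent bundle then bounds the height of the point. This is the mechanism of Grauert's proof of the Mordell conjecture over function fields \cite{Grauert}; here it runs over a number field, with the tangency taking the place of the missing derivation. For Theorem~\ref{ff} we use instead an inequality of Yamanoi \cite{Yamanoi} to show that $t$ has large degree.

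Two further ideas have precedents. Preimage curves of small genus are studied by Xie \cite{Xie} and Pakovich \cite{Pak1}, and our Corollary~\ref{levels}(b) is close to the description of invariant curves in \cite{Pak2}. Function field inequalities were applied to unlikely intersections in \cite{BMZ2}.

The paper is organized as follows. Section~\ref{notation} fixes notation and states the two main outside results. Section~\ref{genus} shows that few preperiodic curves have small genus, and Section~\ref{tangent} proves the required ampleness. Theorem~\ref{main} and Corollary~\ref{finite} are proved in Section~\ref{proofmain}, and Theorem~\ref{ff} in Section~\ref{proofff}. Section~\ref{further} discusses what remains.

\section{Notation and preliminaries}\label{notation}

We write $h$ for the Weil height on $\bP^1(\kbar)$. We also write $h$ for a Weil height on $B(\kbar)$ attached to an ample divisor on the completion of $B$, normalized so that $h\ge1$. The letters $C$ and $c$ denote positive constants which do not depend on $t,m,n$ and may change from line to line.

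Our statements are unaffected if we remove finitely many points from $B$, replace $B$ by a finite \'etale cover, or replace $k$ by a finite extension. We do so freely.

By Call and Silverman \cite[Theorems 3.1 and 4.1]{CS},
\begin{equation}\label{CS1}
|\hh_t(x)-h(x)|\le Ch(t)\qquad(x\in\bP^1(\kbar)),
\end{equation}
and, since $a$ and $b$ are active, there is $H$ such that
\begin{equation}\label{CS2}
\hh_t(a(t))\ge ch(t)\quad\text{and}\quad\hh_t(b(t))\ge ch(t)\qquad\text{if }h(t)\ge H.
\end{equation}

A curve in $\bP^1\times\bP^1$ is \emph{fibral} if one of its projections is constant. If a fixed curve $V$ over $\Kbar$ has no fibral component, then for all but finitely many $t$,
\begin{equation}\label{compare}
h(x)\le C(h(y)+h(t))\quad\text{and}\quad h(y)\le C(h(x)+h(t))\qquad((x,y)\in V_t).
\end{equation}
This follows by bounding the height of a root of a polynomial by the height of its coefficients. For the same reason, the specializations at $t$ of a fixed finite subset of $\bP^1(\Kbar)$ have height at most $Ch(t)$. This applies to the critical points of $f$, and to the coordinates of the singular points of a fixed reduced curve.

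We use the following result of Levin \cite{Levin}; see also \cite{GNY}.

\begin{thm}[Levin]\label{levin}
Let $f\in\C(z)$ be non-exceptional of degree at least $2$, with measure of maximal entropy $\mu$. Let $U$ be a disc centred at a point of the Julia set. Let $\mathcal S$ be a normal family of holomorphic maps $\sigma:U\to\bP^1$, each satisfying $\sigma^*\mu=c_\sigma\mu|_U$ for some $c_\sigma>0$. If no sequence in $\mathcal S$ converges to a constant, then $\mathcal S$ is finite.
\end{thm}

We also use the following case of \cite[Theorem 2]{Yamanoi}.

\begin{thm}[Yamanoi]\label{yamanoi}
Let $s\ge3$ and $\epsilon>0$. There is a constant $C(s,\epsilon)$ such that, for every compact Riemann surface $Y$ and all distinct rational functions $u,\beta_1,\dots,\beta_s$ on $Y$,
\[
(s-2-\epsilon)\deg u\le\sum_{i=1}^s\#\{z\in Y:u(z)=\beta_i(z)\}+C(s,\epsilon)\bigl(\max_i\deg\beta_i+g(Y)+1\bigr).
\]
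\end{thm}

\section{Preperiodic curves of small genus}\label{genus}

Let $V\subset\bP^1\times\bP^1$ be an irreducible non-fibral curve over $\Kbar$. Let $\tV$ be its normalization, of genus $g$, and let $x,y:\tV\to\bP^1$ be the projections, of degrees $p$ and $q$. We call $q/p$ the \emph{slope} of $V$. Applying $f^i\times f^j$ multiplies the slope by $d^{j-i}$.

\begin{prop}\label{finiteness}
For each $R\ge1$ there are only finitely many irreducible non-fibral preperiodic curves with
\[
R^{-1}\le q/p\le R\qquad\text{and}\qquad 2g-2+2p\le Rp.
\]
\end{prop}

\begin{proof}
Suppose there is an infinite sequence of such curves. They and $f$ are defined over a countable field, so we may work over $\C$. Let $\mu$ be the measure of maximal entropy of $f$. It has continuous local potentials and satisfies $f^*\mu=d\mu$.

We first claim that on every irreducible non-fibral preperiodic curve,
\begin{equation}\label{measures}
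x^*\mu/p=y^*\mu/q.
\end{equation}
Suppose $V$ has period $\ell$, and let $\varphi$ be the self-map of $\tV$ induced by $F^\ell$. Write $x^*\mu/p-y^*\mu/q=dd^cu$ with $u$ continuous. Then $u\circ\varphi-d^\ell u$ is constant. As $\varphi$ is surjective, $u$ and $u\circ\varphi$ have the same oscillation, so $u$ is constant. If $V$ is only preperiodic, pulling back from a periodic image shows that $x^*\mu$ and $y^*\mu$ are proportional. Comparing masses gives \eqref{measures}.

Fix $M>5R$ disjoint discs $U_1,\dots,U_M$ centred on the Julia set, and let $V$ be a curve of our sequence. The degrees of the components of the sets $x^{-1}(U_i)$ add up to $Mp$. By Riemann--Hurwitz, a component of degree $r\ge2$ carries ramification at least $r-1\ge r/2$. The total ramification of $x$ is $2g-2+2p\le Rp$. Hence at least $(M-2R)p$ components have degree one. At most $3q\le3Rp$ of them meet $y^{-1}(\{0,1,\infty\})$. So for some $i$ the curve $V$ contains the graph of a holomorphic map
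\[
\sigma_V:U_i\to\bP^1\setminus\{0,1,\infty\},
\]
and $\sigma_V^*\mu=(q/p)\mu|_{U_i}$ by \eqref{measures}.

Passing to a subsequence, we may assume that $i$ is fixed. The maps $\sigma_V$ are distinct, and they form a normal family by Montel's theorem. If a sequence of them tended to a constant, the measures $\sigma_V^*\mu$ would tend weakly to $0$, because $\mu$ has continuous potentials. But $\sigma_V^*\mu\ge R^{-1}\mu|_{U_i}\ne0$. This contradicts Theorem~\ref{levin}.
\end{proof}

Let $\Gamma$ be a finite union of non-fibral curves with $F(\Gamma)=\Gamma$, for example the diagonal $\Delta$. An irreducible curve $V$ has \emph{level} $j\ge1$ with respect to $\Gamma$ if $F^j(V)\subset\Gamma$ and $F^{j-1}(V)\not\subset\Gamma$. There are finitely many curves of each level, and a curve has at most one level. Each such curve is non-fibral and preperiodic, and has the slope of some component of $\Gamma$.

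\begin{cor}\label{levels}
\begin{enumerate}
\item[(a)] For each $\Gamma$ as above, all curves of sufficiently large level have genus at least $2$.
\item[(b)] There is such a $\Gamma$, defined over $K$, with the property that every irreducible non-fibral preperiodic curve is mapped into $\Gamma$ by some $f^m\times f^n$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) is immediate from Proposition~\ref{finiteness}. For (b), the normalization of a periodic curve has a self-map of degree greater than one, so its genus is at most $1$. Hence there are finitely many non-fibral periodic curves with slope in $[1,d)$. Let $\Gamma$ be their union. It is Galois stable, and $F$ permutes its components. The maps $f^i\times f^j$ commute with $F$ and so take periodic curves to periodic curves. We can therefore map any non-fibral preperiodic curve to a periodic one, and then move its slope into $[1,d)$.
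\end{proof}

\section{Tangent bundles of preimages of the diagonal}\label{tangent}

In this section $k$ is a number field, and levels are taken with respect to $\Delta$, so that $p=q$. Let $\partial$ be a nonzero derivation of $K$ over $\Qbar$, extended to $\Kbar$; its field of constants is $\Qbar$. Let $T$ be the tangent bundle of $\bP^1$. We view $f'$ as a map $T\to f^*T$. We view $\partial f$, the derivative of $f$ with respect to the parameter, as a regular section of $f^*T$.

Let $V$ be a curve of level $j$. Consider the derivations $D$ of $\Kbar(V)$ whose restriction to $\Kbar$ is $\lambda\partial$ for some $\lambda\in\Kbar(V)$. The triples $(\lambda,Dx,Dy)$ are the rational sections of a subbundle of rank two
\[
T_V\subset\cO\oplus x^*T\oplus y^*T
\]
on $\tV$. Away from the singular points of $V$, it is the tangent bundle of the surface swept out by $V$ as the parameter varies. Let $T_V^0\subset T_V$ be the line subbundle on which $\lambda=0$. It is the saturation of the tangent bundle of $\tV$ in $x^*T\oplus y^*T$. So, if $e_x(P)$ and $e_y(P)$ are the ramification indices of $x$ and $y$ at $P$,
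\[
-\deg T_V^0=2g-2-\sum_{P\in\tV}\bigl(\min(e_x(P),e_y(P))-1\bigr).
\]
Because of the cusps of $V$, large genus does not by itself make this number positive.

\begin{lemma}\label{negative}
There is $J_0$ such that $\deg T_V^0<0$ for all $V$ of level at least $J_0$.
\end{lemma}

\begin{proof}
Let $E$ be the product of the local degrees of $f$ at its critical points. Let $P\in\tV$, and let $r$ and $r'$ be the local degrees of $f^j$ at $x(P)$ and $y(P)$. In suitable formal coordinates, $F^{-j}(\Delta)$ has the equation $X^r=Y^{r'}$ at this point. Thus $e_x=r'/\gcd(r,r')$ and $e_y=r/\gcd(r,r')$ are coprime.

Write $r=r_1r_2$, where $r_1$ and $r_2$ are the products of the local degrees of $f$ at the non-periodic and at the periodic terms of $x(P),\dots,f^{j-1}(x(P))$. Write $r'=r_1'r_2'$ in the same way. The non-periodic terms are distinct, so $r_1$ and $r_1'$ divide $E$. The periodic terms, if there are any, form a final segment which runs around the cycle of the common image $f^j(x(P))=f^j(y(P))$. So one of $r_2,r_2'$ divides the other. It follows that one of $e_x,e_y$ divides $E$.

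By coprimality, either $e_x=e_y=1$ or $e_x\ne e_y$. In both cases $e_x-1\le E|e_x-e_y|$. The Riemann--Hurwitz formulas for $x$ and $y$ give
\[
\sum_P|e_x(P)-e_y(P)|=4p-2\deg T_V^0.
\]
If $\deg T_V^0\ge0$, we conclude that $2g-2+2p=\sum_P(e_x(P)-1)\le4Ep$. By Proposition~\ref{finiteness} this holds for only finitely many $V$.
\end{proof}

\begin{prop}\label{ample}
If $f$ is not isotrivial, then the dual of $T_V$ is ample for all $V$ of sufficiently large level.
\end{prop}

\begin{proof}
In characteristic zero, a vector bundle on a curve is ample if all its nonzero quotient bundles have positive degree \cite[Theorem 2.4]{Hartshorne}. Let $V$ have level at least $J_0$. Since $T_V/T_V^0$ embeds in $\cO$ by $\lambda$, we have $\deg T_V<0$. A line subbundle of $T_V$ other than $T_V^0$ also embeds in $\cO$. It therefore has negative degree, unless it is generated by a global section with $\lambda=1$. Such a section is a derivation $D$ extending $\partial$ for which $Dx$ and $Dy$ are regular sections of $x^*T$ and $y^*T$. Call such a $D$ \emph{regular}. Assume, for a contradiction, that curves of arbitrarily large level have regular derivations.

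\emph{Step 1: compatibility.} Let $V'$ have a regular derivation $D'$, and suppose that $V=F(V')$ has level at least $J_0$. Let $\varphi:\tV'\to\tV$ be the induced map, and let $x',y'$ be the coordinates on $V'$. Then
\begin{equation}\label{chain}
D'x=f'(x')\,D'x'+\partial f(x'),
\end{equation}
and similarly for $y$. So the restriction of $D'$ to $\Kbar(V)$ is a regular section of $\varphi^*T_V$ with $\lambda=1$. Its trace, divided by $\deg\varphi$, is a regular derivation $D$ of $V$. The difference between the two is a regular section of $\varphi^*T_V^0$, which has negative degree. Hence $D'$ extends $D$.

By K\"onig's lemma there is now an infinite chain of curves $V_j$ of level $j\ge J_0$, with $F(V_{j+1})=V_j$, and a derivation $D$ of the union of their function fields which is regular on each of them. Write $x_j$ for the first coordinate on $V_j$, so that $x_j=f(x_{j+1})$.

\emph{Step 2: descent to $\bP^1$.} Put $M_j=\Kbar(V_{J_0})(x_j)$. This field is algebraic over $\Kbar(V_{J_0})$, so it is stable under $D$. Since $M_{j+1}=M_j\cdot\Kbar(x_{j+1})$, the degrees $[M_j:\Kbar(x_j)]$ do not increase, and they equal a constant $e$ for large $j$. For such $j$, the trace from $M_{j+1}$ to $\Kbar(x_{j+1})$ restricts to the trace from $M_j$ to $\Kbar(x_j)$. Define
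\[
w_j(x_j)=e^{-1}\operatorname{Tr}_{M_j/\Kbar(x_j)}(Dx_j).
\]
As the trace of a regular section of $x_j^*T$, this is a regular vector field on $\bP^1$. Taking traces in \eqref{chain} gives, for large $j$,
\begin{equation}\label{w}
w_j\circ f=f'\,w_{j+1}+\partial f.
\end{equation}

\emph{Step 3: isotriviality.} The vector fields $u_j=w_j-w_{j+1}$ satisfy $u_j\circ f=f'u_{j+1}$. Hence $u_j\circ f^2=(f^2)'u_{j+2}$, and $u_j$ vanishes at all critical values of $f^2$.

If $u_j\ne0$, then $f^2$ has only two critical values, and it is totally ramified over both. They are also the critical values of $f$. The unique $f$-preimage of each of them is again a critical value of $f$. So they form a totally invariant pair, and $f$ is conjugate to $z^{\pm d}$, contrary to \eqref{H}.

Thus $w_j=w_{j+1}=:w$. For $z\in\bP^1(\Kbar)$ put $\varepsilon(z)=\partial z-w(z)$. By \eqref{w} we have $\varepsilon(f(z))=f'(z)\varepsilon(z)$. So $\varepsilon$ vanishes at every periodic point whose multiplier is not $1$. Choose a coordinate over $\Kbar$ in which three such points are $0,1,\infty$. In this coordinate the derivation $\partial+w\,d/dz$ has the same form, with a new regular vector field $w$ which still satisfies \eqref{w}. The new $w$ vanishes at three points, so it is zero. Then $\partial f=0$ in this coordinate, and $f$ is isotrivial. This is the required contradiction.
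\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

If $f$ is isotrivial, we change the base and the coordinate so that $f$ is constant; then $a$ and $b$ are nonconstant, since they are active. Fix a level $J$ at which Lemma~\ref{negative} holds and, if $f$ is not isotrivial, at which Proposition~\ref{ample} holds as well. We may assume that all curves of level $J$ are defined over $K$.

We may also assume that $B$ is closed in an affine space, that $\partial$ is a nowhere vanishing vector field on $B$, and that $f$ has a homogeneous lift $\Phi$ with coefficients in $\cO(B)$ and invertible resultant. Finally, we assume that $a$ and $b$ have nowhere vanishing lifts in $\cO(B)^2$ and, in the constant case, that $\partial a$ and $\partial b$ vanish nowhere.

Given $t\in B(\Qbar)$, sums over $v$ run over the places of a number field containing $k(t)$, with the usual weights $n_v$. Let $\|\cdot\|_v$ be the maximum norm. The tangent vector to $\bP^1$ at $[X]$ represented by $X'$ has norm $|X\wedge X'|_v/\|X\|_v^2$. Put $\tau_j=(\partial a_j)(t)$ and $\tau_j'=(\partial b_j)(t)$.

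\begin{lemma}\label{linear}
For all $i,j\ge0$,
\[
\sum_vn_v\log\max\{1,|\tau_i|_v,|\tau_j'|_v\}\le C(i+j+1)h(t).
\]
\end{lemma}

\begin{proof}
Write $c_v$ for quantities of the form $\gamma_v\max(1,\|t\|_v)^M$. Here $M$ is fixed, and $\gamma_v\ge1$ depends only on the place of $k$ below $v$ and equals $1$ for almost all such places. Then $\sum_vn_v\log c_v\le Ch(t)$, and each fixed regular function on $B$ is bounded at $t$ by some $c_v$. Since the resultant is invertible, $\|\Phi(X)\|_v\ge c_v^{-1}\|X\|_v^d$.

Let $X$ be a lift of $a_i$. By Euler's identity,
\[
\Phi(X)\wedge\partial\bigl(\Phi(X)\bigr)=d^{-1}\det(D\Phi(X))\,(X\wedge\partial X)+\Phi(X)\wedge(\partial\Phi)(X).
\]
Dividing by $\|\Phi(X)\|_v^2$ gives $\max(1,|\tau_{i+1}|_v)\le c_v\max(1,|\tau_i|_v)$, with $c_v$ independent of $i$. Hence $\max(1,|\tau_i|_v)\le c_v^{i+1}$. The same holds for $\tau_j'$, and we sum over $v$.
\end{proof}

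\begin{prop}\label{key}
For all but finitely many $t$, every multiple first collision $(m,n)$ at $t$ satisfies
\begin{equation}\label{keyineq}
d^m\hh_t(a(t))=d^n\hh_t(b(t))\le C(m+n+1)h(t),
\end{equation}
unless $f$ is constant and the orbits of $a(t)$ and $b(t)$ both contain a critical point.
\end{prop}

\begin{proof}
If $\min(m,n)<J$, then \eqref{keyineq} follows from \eqref{CS1}. Suppose next that the graphs of $a_m$ and $b_n$ are transversal at $t$. For $i\ge0$,
\[
\tau_{m+i+1}-\tau'_{n+i+1}=f_t'(a_{m+i}(t))\,(\tau_{m+i}-\tau'_{n+i}).
\]
As the collision is multiple, some $a_{m+i}(t)$ is a critical point of $f_t$. Then $d^m\hh_t(a(t))\le\hh_t(a_{m+i}(t))\le Ch(t)$.

So we may assume that $m,n\ge J$ and that the graphs of $a_m$ and $b_n$ are tangent at $t$. Put
\[
P=(a_{m-J}(t),b_{n-J}(t)).
\]
By \eqref{CS1}, it is enough to show that $h(P)\le C(m+n+1)h(t)$, where $h(P)$ is the sum of the heights of the two coordinates.

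The curve $F^{-J}(\Delta)$ is reduced. After shrinking $B$, the singular points of its fibres are specializations of its own singular points, and have height at most $Ch(t)$. So we may assume that $P$ is a smooth point of the fibre at $t$. Then $P$ lies on $V_t$ for a unique component $V$. Since the collision is a first collision, $V$ has level $J$.

After shrinking $B$ once more, for each of these finitely many $V$ we can extend $\tV$ to a smooth projective family $\cV\to B$, and $T_V^0\subset T_V$ to subbundles of $\cO\oplus x^*T\oplus y^*T$ on $\cV$. We regard $P$ as a point of $\cV$. The tangency says that the vector $(1,\tau_{m-J},\tau'_{n-J})$ is tangent to the surface $F^{-J}(\Delta)$, so it lies in the fibre of $T_V$ at $P$.

If $f$ is not isotrivial, put
\[
\mathcal N=T_V,\qquad\eta=(1,\tau_{m-J},\tau'_{n-J}).
\]
If $f$ is constant, then so is $V$, and we put
\[
\mathcal N=T_V^0,\qquad\eta=(0,\tau_{m-J},\tau'_{n-J}).
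\]
In the second case, if $\eta=0$ then the chain rule shows that both orbits contain a critical point. So in both cases we may assume that $\eta$ is a nonzero vector in the fibre of $\mathcal N$ at $P$. In both cases the dual of $\mathcal N$ is ample on the generic fibre of $\cV\to B$.

Let $Q$ be the projective variety of lines in the bundle $\cO\oplus\mathrm{pr}_1^*T\oplus\mathrm{pr}_2^*T$ on $\bP^1\times\bP^1$. The function
\[
h_Q([\eta])=\sum_vn_v\log\|\eta\|_v
\]
is a Weil height on $Q$ for the dual $\cO_Q(1)$ of the tautological bundle. Let $\mathcal P\to\cV$ be the variety of lines in $\mathcal N$. It maps to $Q$, and the pullback of $\cO_Q(1)$ is ample on the generic fibre of $\mathcal P\to B$. So for some $\nu\ge1$ the line bundle
\[
\mathcal M=\cO_Q(\nu)\otimes x^*\cO(-1)\otimes y^*\cO(-1)
\]
is generated by global sections on that fibre. After shrinking $B$, it is generated by finitely many global sections on $\mathcal P$.

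Choose a projective closure of $\mathcal P$ which maps to $Q$ and to the completion of $B$. Our sections extend to it after twisting $\mathcal M$ by a multiple of the points at infinity of $B$. The twisted bundle has no base point in $\mathcal P$, so its height is bounded below on $\mathcal P(\Qbar)$. This means that
\[
h(P)\le\nu\,h_Q([\eta])+Ch(t).
\]
By Lemma~\ref{linear}, $h_Q([\eta])\le C(m+n+1)h(t)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Every multiple collision is preceded by a multiple first collision with the same value of $m-n$. So we need only consider first collisions.

We begin with the parameters excluded in Proposition~\ref{key}. There $f$ is constant. If $a_i(t)$ is critical, then $\hh_t(a(t))\le Cd^{-i}$, and for each $i$ there are finitely many such $t$. The same holds for $b$. So these parameters have bounded height by \eqref{CS2}, and all but finitely many of them satisfy $\hh_t(a(t))+\hh_t(b(t))\le\epsilon$.

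Now suppose that \eqref{keyineq} holds. If $h(t)\ge H$, then \eqref{CS2} gives $d^m+d^n\le C(m+n+1)$. So $m$ and $n$ are bounded, and since $a_m\ne b_n$ this leaves finitely many $t$. This proves (i). Inserting the resulting bound for $h(t)$ in \eqref{keyineq} proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{finite}]
It suffices to find $\epsilon_0>0$ such that $\hh_t(a(t))+\hh_t(b(t))\ge\epsilon_0$ for all but finitely many $t$. Indeed, Theorem~\ref{main}(ii) with $\epsilon=\epsilon_0/2$ then gives the first assertion. For fixed $m-n$ that assertion bounds $m$ and $n$, which gives the second.

Suppose then that $\hh_t(a(t))+\hh_t(b(t))\to0$ along an infinite sequence of distinct parameters. We show that $a$ and $b$ are not independent.

In case (b), this is the dynamical Bogomolov theorem of Ghioca, Nguyen and Ye \cite{GNY}: for a non-exceptional map, a curve in $\bP^1\times\bP^1$ containing such a sequence of small points is preperiodic. In case (c), it is \cite[Theorem 1.3]{JX}: on a non-isotrivial curve with infinitely many parameters of arbitrarily small critical height, any two critical points lie on a preperiodic curve.

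In case (a), Favre and Gauthier \cite{FG} show that $\hh_t(a(t))$ and $\hh_t(b(t))$ are the heights of semipositive adelic ample $\Q$-line bundles $\overline L_a,\overline L_b$ on the completion of $B$, each of self-intersection zero. Rescale them to have the same degree. Zhang's inequality \cite{Zhang} for $\overline L_a+\overline L_b$ gives $\overline L_a\cdot\overline L_b\le0$, so $(\overline L_a-\overline L_b)^2\ge0$. By the arithmetic Hodge index theorem \cite{YZ}, the two rescaled heights differ by a constant, and our sequence shows that the constant is zero.

Thus the two heights are proportional. By \cite[Theorem B]{FG}, there are then integers $N\ge1$ and $r,s\ge0$, and nonconstant polynomials $\alpha,\beta,\rho$ over $\Kbar$, with
\[
\alpha\circ f^N=\rho\circ\alpha,\qquad\beta\circ f^N=\rho\circ\beta,\qquad\alpha(a_r)=\beta(b_s).
\]
The curve $\alpha(f^r(x))=\beta(f^s(y))$ is mapped into itself by $F^N$, and it contains $(a,b)$.
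\end{proof}

\section{Proof of Theorem~\ref{ff}}\label{proofff}

Now $k$ is the function field of a complex curve. Let $\Gamma$ be either $\Delta$ or the curve in Corollary~\ref{levels}(b). Fix $J$ such that all curves of level $J$ with respect to $\Gamma$ have genus at least $2$. After extending $k$ and passing to a cover of $B$, we may assume that $\Gamma$, these curves, and the branch points of their first projections are all defined over $k(B)$.

Let $\cB$ be a smooth projective complex surface, fibred over the curve with function field $k$, whose generic fibre is the completion of $B$. Let $S$ be the class of a fibre, and choose an ample divisor $A$ such that $A-S$ is ample. A point $t\in B(\kbar)$ determines an irreducible curve $Z\subset\cB$, with normalization $\tZ$. We put
\[
\delta=[k(t):k]=S\cdot Z,\qquad h(t)=(A\cdot Z)/\delta.
\]
A point $u\in\bP^1(k(t))$ is a rational function on $\tZ$, and $h(u)=(\deg u)/\delta$.

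\begin{lemma}\label{adjunction}
We have $g(\tZ)\le C\delta\,(A\cdot Z)$.
\end{lemma}

\begin{proof}
The class $A'=A-\frac{A^2}{2A\cdot S}S$ has $A'^2=0$ and $A'\cdot S=A\cdot S$. Apply the Hodge index theorem to the component of $Z$ orthogonal to $A'$ and $S$. This gives
\[
Z^2\le2(A'\cdot Z)(S\cdot Z)/(A\cdot S)\le2\delta\,(A\cdot Z).
\]
Since $K_{\cB}\cdot Z\le C\,A\cdot Z$, the adjunction formula completes the proof.
\end{proof}

\begin{prop}\label{mordell}
Let $V$ be a curve of level $J$. For all but finitely many $t$, every $k(t)$-rational point $(u,u')$ of $V_t$ satisfies $h(u)+h(u')\le C\delta h(t)$.
\end{prop}

\begin{proof}
By \eqref{compare} it suffices to bound $h(u)$. Let $\beta_1,\dots,\beta_s$ be the branch points of $x:\tV\to\bP^1$. We have $s\ge3$, since $g\ge2$. Let $D$ be the reduced divisor $x^{-1}(\{\beta_1,\dots,\beta_s\})$. Then
\[
\deg D=ps-(2g-2+2p)\le p(s-2)-2.
\]
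So with $\theta=s-2-1/p$, the $\Q$-divisor class $\theta\,x^*\cO(1)-D$ has positive degree, and some multiple of it is base point free.

Choose a smooth projective threefold $\cV$ with a morphism $\pi:\cV\to\cB$ whose generic fibre is $\tV$, and on which $x$ is a morphism. Let $\mathcal D$ be the closure of $D$. There are a curve $\mathcal E\subset\cB$ and integers $\ell,e\ge1$ such that the following hold over $\cB\setminus\mathcal E$:
\begin{itemize}
\item the fibres of $\pi$ are the normalizations of the fibres of $V$;
\item the $\beta_i$ are morphisms to $\bP^1$ with distinct values, and the locus where $x$ equals some $\beta_i$ is $\mathcal D$;
\item the linear system $|\ell(\theta\,x^*\cO(1)-\mathcal D)+e\pi^*A|$ on $\cV$ has no base point.
\end{itemize}
Discard the finitely many $t$ with $Z\subset\mathcal E$.

If $(u,u')$ is a singular point of $V_t$, or if $u=\beta_i(t)$ for some $i$, then $h(u)\le Ch(t)$. Otherwise the point lifts to a map $\gamma:\tZ\to\cV$ whose image is not contained in $\mathcal D$. The three properties above give
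\[
\sum_{i=1}^s\#\{z\in\tZ:u(z)=\beta_i(z)\}\le\deg\gamma^*\mathcal D+s\,(\mathcal E\cdot Z)\le\theta\deg u+C\,A\cdot Z.
\]
The $\beta_i$ restrict to distinct functions on $\tZ$, of degree at most $C\,A\cdot Z$. Theorem~\ref{yamanoi} with $\epsilon=1/(2p)$, followed by Lemma~\ref{adjunction}, yields
\[
\deg u\le C\bigl(g(\tZ)+A\cdot Z\bigr)\le C\delta\,(A\cdot Z).
\]
Dividing by $\delta$ gives $h(u)\le C\,A\cdot Z=C\delta h(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ff}]
Suppose that $(a_m(t),b_n(t))\in\Gamma_t$. Decreasing $m$ and $n$ together, we may assume that $\min(m,n)=0$ or that $(a_{m-1}(t),b_{n-1}(t))\notin\Gamma_t$. We claim that, apart from finitely many $t$,
\begin{equation}\label{lower}
d^m\hh_t(a(t))+d^n\hh_t(b(t))\le C\delta h(t).
\end{equation}
If $\min(m,n)<J$, this follows from \eqref{CS1} and from \eqref{compare} for $\Gamma$. Otherwise $(a_{m-J}(t),b_{n-J}(t))$ is a $k(t)$-rational point of $V_t$ for some $V$ of level $J$, and \eqref{lower} follows from Proposition~\ref{mordell} and \eqref{CS1}.

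We next prove that, again apart from finitely many $t$,
\begin{equation}\label{upper}
\delta h(t)=A\cdot Z\le C(d^m+d^n).
\end{equation}
Fix homogeneous lifts of $f$, $a$ and $b$, and a bihomogeneous equation for $\Gamma$. Their coefficients are rational functions on $\cB$, with poles bounded by a fixed effective divisor $E$. Substitute the resulting lifts of $a_m$ and $b_n$ in the equation. We obtain a rational function on $\cB$, which is nonzero because $a$ and $b$ are independent. Its poles are bounded by $C(d^m+d^n)E$, so its divisor of zeros has $A$-degree at most $C(d^m+d^n)$. It vanishes along $Z$ whenever $Z$ is not a component of $E$. This proves \eqref{upper}.

If $h(t)\ge H$, then \eqref{CS2}, \eqref{lower} and \eqref{upper} give
\[
c\,(d^m+d^n)\,h(t)\le C(d^m+d^n).
\]
Hence $h(t)$ is bounded.

Take for $\Gamma$ the curve in Corollary~\ref{levels}(b). This proves (i) for all non-fibral preperiodic curves, and these include the components of the curves $f^m(x)=f^n(y)$. If $(a(t),b(t))$ lies on $V_t$ for a fibral preperiodic curve $V$, then $a(t)$ or $b(t)$ is preperiodic, and $h(t)<H$ by \eqref{CS2}. This completes the proof of (i).

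Finally take $\Gamma=\Delta$. As $h(t)$ is bounded, \eqref{lower} is statement (ii). Our changes of $k$ and $B$ alter $[k(t):k]$ only by a bounded factor.
\end{proof}

\section{Further questions}\label{further}

The main question left open is Conjecture~\ref{conj} for transversal collisions over number fields. The argument of Section~\ref{proofff} shows what is missing, namely an arithmetic counterpart of Proposition~\ref{mordell}. That would be an inequality of Vojta's type for points of unbounded degree, uniform in a family of curves. For powers in a torus, Amoroso, Masser and Zannier \cite{AMZ} obtain bounded height without such an inequality, but their method uses the differential equation satisfied by $t\mapsto\alpha(t)^n$. We know of no substitute for it when $f$ is not exceptional.

Corollary~\ref{finite} does not cover tangencies with $d^{\min(m,n)}\le C(m+n+1)$, such as multiple solutions of $f_t^m(a(t))=b(t)$. In that range the term from Lemma~\ref{linear} dominates. On the other hand, hypotheses (a)--(c) of the corollary enter only through the lower bound for $\hh_t(a(t))+\hh_t(b(t))$. Its conclusion therefore holds for every family in which the small height version of the question in \cite{GHT} has a positive answer.

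One would also like to treat the orbits of two different maps, as in \cite{DGKNTY}. Our argument would then need a replacement for the identity \eqref{measures}, on which Proposition~\ref{finiteness} rests.

\end{document}
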